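\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Den}{\mathrm{Den}}
\newcommand{\pDen}{\partial\mathrm{Den}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\JJ}{\mathsf{J}}
\newcommand{\JB}{\overline{\mathsf{J}}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\xx}{\mathbf{x}}
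\newcommand{\yy}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}

\title{Arithmetic Siegel--Weil formulas of every rank at parahoric levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

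\begin{document}

\begin{abstract}
We prove the part of the arithmetic Siegel--Weil formula belonging to an inert place, for Fourier coefficients of every rank, on compact unitary Shimura varieties with arbitrary parahoric level at that place. The formula covers special cycles of all types and all the integral Hodge bundles, and it contains a Siegel--Weil formula for each Kottwitz--Rapoport stratum at Iwahori level. Its correction terms are given by a single residue formula. In full rank we evaluate the residues and deduce the Iwahori-level conjecture of Cho, He, Lee and Zhang in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kudla--Rapoport conjecture \cite{KR1,KR2} expresses the intersection number of $n$ special divisors on an $n$-dimensional unitary Rapoport--Zink space as the derivative of a representation density. At an inert prime it is a theorem of Li and Zhang \cite{LZ} for hyperspecial and almost self-dual level, and of Luo \cite{Luo}, following \cite{Cho2,CHZ}, for maximal parahoric level. Cho, He, Lee and Zhang \cite{CHLZ} proposed a formula at Iwahori level for divisors of pairwise distinct types, and proved it in dimension $2$. They left open the shape of the formula for general types.

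These statements concern the nonsingular terms of the arithmetic Siegel--Weil formula. The terms of rank $m<n$ involve heights of special cycles of codimension $m$. With self-dual level at the inert primes, they were studied by Chen \cite{Chen} for $m=n-1$, and by Bruinier--Howard \cite{BH} and Guo \cite{Guo} for $m\le1$. Zhu \cite{Zhu} treated the singular terms on the modular curve $X_0(N)$. In this paper we prove one formula for all ranks, all parahoric levels at an inert place, and all types of cycles.

Let $E/E_0$ be a CM extension with $E_0\ne\BQ$. Let $p$ be an odd prime unramified in $E$, and let $v\mid p$ be a place of $E_0$ inert in $E$, with completion $F/F_0$. Let $\bV$ be a hermitian space over $E$ of dimension $n\ge2$, of signature $(n-1,1)$ at one real place and positive definite at the others. Put $V=\bV_v$, and let $\BV$ be the other hermitian space of dimension $n$ over $F$. Set
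\[
\TT=\{t\in\BZ: t\equiv\val\det V \bmod 2\},\qquad \JJ=\BZ\setminus\TT .
\]
We choose lattices $\Lambda_i\subset V$ for $i\in\TT$ and $\Lambda_i\subset\BV$ for $i\in\JJ$ such that
\[
\Lambda_i\overset{1}{\subset}\Lambda_{i+2},\qquad \Lambda_i^\vee=\Lambda_{-i},\qquad \Lambda_{i+2n}=\pi^{-1}\Lambda_i .
\]
For a nonempty set $\hh\subset\TT\cap[0,n]$, put $\TT_\hh=\pm\hh+2n\BZ$, and let $K^{[\hh]}\subset\U(V)$ be the stabilizer of the $\Lambda_t$ with $t\in\TT_\hh$. Let $\CM^{[\hh]}$ be the integral model of \cite{RSZ} of level $K^{[\hh]}K^v$, with $K^v$ fixed. For each $t\in\TT_\hh$ it carries an abelian scheme $\CA_t$ and a line bundle $\CL_t$, the inverse of the Hodge bundle of $\CA_t$.

Fix a totally positive definite hermitian space $\bW$ over $E$ of dimension $m$, together with integrality conditions away from $v$. A basis $\xx=(x_1,\dots,x_m)$ of $\bW_v$ and a type $\alpha\in\TT_\hh^m$ define a derived special cycle $\CZ_\alpha(\xx)$ of codimension $m$, on which $x_i$ is a homomorphism to $\CA_{\alpha_i}$. As in \cite{CHLZ}, the types $-h$ and $h$ correspond to $\CZ$-cycles and $\mathcal Y$-cycles of index $h$. Let $P$ be a homogeneous polynomial of degree $n-m$ in variables $\ell_t$, $t\in\TT_\hh$. Substituting the metrized bundle $\widehat\CL_t$ for $\ell_t$ gives a height $\hgt_P(\CZ_\alpha(\xx))$ (Definition \ref{def:cycles}). We write $P(\one)$ for the sum of the coefficients of $P$.

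On the analytic side, we define a linear form $\langle\,\cdot\,\rangle$ on polynomials of degree $n$ by an explicit residue formula (Definition \ref{def:vol}). Let $1_\alpha$ be the characteristic function of $\prod_i\Lambda_{\alpha_i}$. It gives a Siegel--Weil section on $\U(m,m)$ at the point $s_0=(n-m)/2$. For a monomial $P$, we deform this section by multiplying its value at an element $w$ of the affine Weyl group by
\[
X^{\langle \ell_{w\alpha}P\rangle},\qquad X=q^{-2(s-s_0)},\qquad \ell_\alpha=\ell_{\alpha_1}\cdots\ell_{\alpha_m}.
\]
The normalized Whittaker integral of the deformed section has value $\Den_\alpha(\xx)$ at $X=1$, which is a weighted representation density. Applying $-d/dX$ at $X=1$ gives $\pDen_{\alpha,P}(\xx)$. We extend this linearly in $P$ (Definition \ref{def:den}).

\begin{theorem}\label{thm:main}
Let $0\le m\le n$. There are constants $\kappa$ and $c$, independent of $\hh$, $\xx$, $\alpha$ and $P$, such that
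\[
\vol(K^{[\hh]})\,\hgt_P(\CZ_\alpha(\xx))=\kappa\,\pDen_{\alpha,P}(\xx)+c\,P(\one)\,\Den_\alpha(\xx).
\]
\end{theorem}

The right side has the shape which the Leibniz rule gives to the derivative of a Fourier coefficient of an Eisenstein series, with $\kappa$ and $c$ accounting for the places other than $v$. Up to sign, $\kappa$ is a mass (Proposition \ref{prop:ss}). We do not compute $c$, which depends on the metrics away from $v$. It is determined by any one instance with $P(\one)\Den_\alpha(\xx)\ne0$. Thus one height determines the heights for all Gram matrices, types, Hodge bundles and parahoric levels at $v$.

The constant $c$ drops out when $P(\one)=0$. At Iwahori level, the differences $\ell_{j+1}-\ell_{j-1}$ are the classes of vertical divisors whose intersections are the closed Kottwitz--Rapoport strata. So Theorem \ref{thm:main} gives the degree of every special cycle on every such stratum.

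The constant $c$ also drops out when $m=n$. For a basis $\xx$ of $\BV$, let $\CI^\hh_\alpha(\xx)$ be the intersection number of \cite{CHLZ}. It is the Euler characteristic of the derived intersection, in the Rapoport--Zink space $\CN_n^{[\hh]}$, of the $n$ divisors of types $\alpha_i$ attached to the $x_i$.

\begin{theorem}\label{thm:local}
For every finite unramified extension $F_0/\BQ_p$, every $\hh$ and every $\alpha\in\TT_\hh^n$,
\[
\CI^\hh_\alpha(\xx)=\vol(K^{[\hh]})^{-1}\,\pDen_{\alpha,1}(\xx).
\]
\end{theorem}

This answers the questions on change of level and on a uniform formula raised in \cite[\S4]{CHLZ}. For maximal parahoric level it is another form of the theorems of \cite{LZ,Luo}, which we do not use. Evaluating $\langle\,\cdot\,\rangle$, we obtain \cite[Conjecture 1.1]{CHLZ} with exactly the predicted coefficients. The densities $W_\beta$ and $W'_\alpha$ below are recalled in Section \ref{sec:conj}.

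\begin{theorem}\label{thm:conj}
Let $n=2N$, $\hh=\{1,3,\dots,n-1\}$ and $\alpha=(1-n,3-n,\dots,n-1)$. If $B$ is the Gram matrix of a basis $\xx$ of $\BV$, then
\[
\CI^\hh_\alpha(\xx)=\frac{q^{6N^2-N}}{(q+1)^2(q^2-1)^{N-1}}\Big\{W'_\alpha(B)-\sum_\beta q^{n(1-b_1)}C_{n-1-b_N}W_\beta(B,0)\Big\}.
\]
The sum is over $\beta=(-b_N,\dots,-b_1,b_1,\dots,b_N)$ with $b_1\in\{0,1\}$ and $b_{a+1}-b_a\in\{0,2\}$, and
\[
C_0=0,\qquad C_i=(-1)^{\lceil i/2\rceil}\Big(\frac1{1-(-q)^i}-\frac1{1-(-q)^{i+1}}\Big)\quad(i\ge1).
\]
\end{theorem}

The proof takes place at Iwahori level, where the kernels of the isogenies $\CA_{t}\to\CA_{t+2}$ are Raynaud group schemes. This gives exact local equations for the differences of consecutive special divisors. From them we derive three reduction formulas whose error terms lie on supersingular strata (Proposition \ref{prop:georel}). The form $\langle\,\cdot\,\rangle$ is chosen so that the analytic side obeys the same formulas. The error terms agree because of a Fourier transform identity on supersingular curves (Proposition \ref{prop:fourier}). This settles $m=n$. For $m<n$ some flat cycles remain, and we compare them by pushing forward to the next parahoric levels.

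Difference divisors were used by Terstiege \cite{Ter}. Proposition \ref{prop:fourier} is a case of the local modularity found in \cite{LZ} and conjectured at maximal parahoric level in \cite{Zha}; a closely related statement about toy shtukas is due to Ding \cite{Ding}. The computation of arithmetic volumes from relations among tautological classes has a function field counterpart in \cite{FYZ}.

\subsection*{Notation}
\begin{enumerate}
\item The residue field of $F_0$ has $q=p^f$ elements, and $\pi=p$. We write $\breve O$ for the completed maximal unramified extension of $O_F$, and $\BF$ for its residue field.
\item We fix a character $\psi$ of $F_0$ of conductor $O_{F_0}$ and use self-dual measures. For a hermitian space $V'$ over $F$, put $\sgn V'=(-1)^{\val\det V'}$.
\item The Iwahori subgroups of $\U(V)$ and $\U(\BV)$ fixing all the $\Lambda_i$ are $K$ and $\BK$. For $j\in\JJ$, the stabilizer of $\Lambda_j$ is $\BK_j$. We put $\JB=\JJ/2n\BZ$ and $e=|\JJ\cap\{0,n\}|$.
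\end{enumerate}

\section{Weighted representation densities}\label{sec:den}

\subsection{The volume functional}

\begin{definition}
Let $R=\BQ[\xi,\ell_t:t\in\TT]/(\ell_{t+2n}-\ell_t-\xi)$, graded by degree. Let $\one$ be the point $\ell_t=1$, $\xi=0$.
\begin{enumerate}
\item For $j\in\JJ$, put
\[
d_j=\ell_{j+1}-\ell_{j-1},\qquad r_j=\ell_{j+1}-q^2\ell_{j-1}-qd_{-j},\qquad \rho_j=d_jr_j .
\]
Both $d_j$ and $r_j \bmod \xi$ depend only on the class of $j$ in $\JB$, and $\sum_{j\in\JB}d_j=\xi$.
\item For $J\subset\JB$, put $d_J=\prod_{j\in J}d_j$ and $r_J=\prod_{j\in J}r_j$. Put $s_j=d_j$ if $n\mid j$, and $s_j=d_jd_{-j}$ otherwise.
\item Let $\mathfrak d$ be the ideal generated by the $d_j$. Its homogeneous elements are those vanishing at $\one$. Let $\mathfrak a$ be the ideal generated by the $\xi d_j$ and the $\rho_j$.
\end{enumerate}
\end{definition}

For $J\ne\emptyset$, let $\delta_J$ be the determinant of the forms $r_j$ $(j\in J)$ and $d_j$ $(j\notin J)$ in the basis $(\ell_{j+1})_{j\in\JB}$ of $R_1/\BQ\xi$.

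\begin{lemma}\label{lem:span}
We have $\delta_J\neq0$. For $1\le k\le n$, the space $\mathfrak d_k$ is spanned modulo $\mathfrak a$ by the $d_J$ with $|J|=k$.
\end{lemma}
\begin{proof}
Since $r_j\equiv\ell_{j+1}\bmod p$, we have $\delta_J\equiv1\bmod p$. Hence the product of $d_J$ with any linear form is congruent modulo $\mathfrak a$ to a combination of the $d_{J\cup\{j\}}$ with $j\notin J$. Now use induction on $k$.
\end{proof}

Let $j_0$ be the element of $\{n,n+1\}\cap\JJ$, and identify $R/\xi$ with $R^0=\BQ[\ell_t:-n<t\le n]$. By Lemma \ref{lem:span}, the only common zero of the $\rho_j$ in $\mathbb P^{n-1}=\operatorname{Proj}R^0$ is $\one$. Let $Y\subset \mathbb P^{n-1}$ be cut out by the $\rho_j$ with $j\ne j_0$. The point $\one$ is a reduced isolated point of $Y$, so $Y$ is finite.

Let $Q$ be a homogeneous rational function of degree $n-2$, regular at $z\in Y$. We write $\Res_zQ$ for the Grothendieck residue of $Q\eta/\prod_{j\ne j_0}\rho_j$ at $z$. Here $\eta$ is the generator of $H^0(\mathbb P^{n-1},\Omega^{n-1}(n))$ for which $\Res_\one Q=Q(\one)$. If $Q$ is a polynomial, then $\sum_{z\in Y}\Res_zQ=0$ by the residue theorem \cite[Ch.~5]{GH}.

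\begin{definition}\label{def:vol}
We define a linear form on $R_n=R^0_n\oplus\xi R_{n-1}$ by
\[
\langle P\rangle=(1-q^2)\sum_{z\in Y,\ z\ne\one}\Res_z(P/\rho_{j_0})\quad(P\in R_n^0),\qquad \langle\xi P\rangle=P(\one)\quad(P\in R_{n-1}).
\]
\end{definition}

\begin{proposition}\label{prop:vol}
The form $\langle\,\cdot\,\rangle$ vanishes on $\mathfrak a_n$, and $\langle d_{\JB}\rangle=\big(\frac{1+q}{1-q}\big)^{e-1}$.
\end{proposition}
\begin{proof}
It clearly kills the multiples of $\xi d_j$, and those of $\rho_j$ for $j\ne j_0$. Let a bar denote the projection to $R^0$. Then $\rho_{j_0}\equiv\bar\rho_{j_0}+\xi\bar r_{j_0}$ modulo $\xi d_{j_0}$. For $Q\in R^0_{n-2}$ the residue theorem gives $\langle\bar\rho_{j_0}Q\rangle=-(1-q^2)Q(\one)=-\langle\xi\bar r_{j_0}Q\rangle$. This proves the first claim.

Let $J\neq\emptyset$ and $k\notin J$. By Cramer's rule, $\delta_Jr_k\equiv\delta_{J\cup\{k\}}d_k$ modulo $\xi$, the $r_j$ with $j\in J$, and the $d_j$ with $j\notin J\cup\{k\}$. Hence $\delta_J\langle d_Jr_{\JB\setminus J}\rangle$ is independent of $J$. For $J=\{j\}$ it equals $(1-q^2)\langle\xi r_{\JB\setminus J}\rangle=(1-q^2)^n$. Finally,
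\[
r_j=(\ell_{j+1}+q\ell_{-j-1})-q(\ell_{1-j}+q\ell_{j-1}).
\]
So $\delta_{\JB}=\det(1-q\sigma')\det(1+q\sigma)$, where $\sigma(t)=-t$ and $\sigma'(t)=2-t$ permute $\TT/2n\BZ$ with $2-e$ and $e$ fixed points. Thus $\delta_{\JB}=(1-q)^e(1+q)^{2-e}(1-q^2)^{n-1}$.
\end{proof}

\subsection{Sections and Whittaker integrals}

Let $G_m=\U(m,m)(F_0)$, with Siegel parabolic $\{\bn(b)\bm(a)\}$. For $V'\in\{V,\BV\}$, the Weil representation on Schwartz functions on $V'^m$ is given by
\[
\omega(\bm(a))\varphi(\yy)=(-q)^{-n\val\det a}\varphi(\yy a),\qquad \omega(\bn(b))\varphi(\yy)=\psi(\tr b(\yy,\yy))\varphi(\yy).
\]
The $i$-th sign change $w_i$ acts by $\sgn V'$ times the Fourier transform in $y_i$. Since $\vol\Lambda_i=q^i$, the affine Weyl group $\widetilde W$ satisfies
\begin{equation}\label{eq:weyl}
\omega(w)1_\alpha=\chi_\alpha(w)1_{w\alpha},\qquad \chi_\alpha(w)=(-q)^{\sum_i(\alpha_i-(w\alpha)_i)/2}.
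\end{equation}
Here $\widetilde W$ acts on $\mathbb R^m$ by signed permutations and translations in $2n\BZ^m$. The walls are $\alpha_i\in n\BZ$ and $\alpha_i\pm\alpha_k\in2n\BZ$. The parahoric subgroup $\Gamma_\alpha\subset G_m$ of a point $\alpha$ is generated by the compact diagonal torus and the elements
\begin{equation}\label{eq:gens}
w^{-1}\bn(b)w,\qquad w\in\widetilde W,\qquad \val b_{ik}\ge((w\alpha)_i+(w\alpha)_k)/2n .
\end{equation}

Only first derivatives matter, so we put $X=1+\epsilon$ with $\epsilon^2=0$. A \emph{section} is a smooth function $\Phi:G_m\to\mathbb C[\epsilon]$ with
\[
\Phi(\bn(b)\bm(a)g)=((-q)^{-n}X)^{\val\det a}\Phi(g).
\]
The group $G_m$ acts on sections by right translation. By the Iwasawa--Bruhat decomposition, a $\Gamma_\alpha$-fixed section is the same as a function on $\widetilde W$ which obeys this rule for monomial matrices $a$ and is right invariant under the stabilizer of $\alpha$. In particular, it is determined by its values on sign changes.

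For a basis $\xx$ of $\bW_v$ with Gram matrix $T$, define the stable integral
\[
\Wh_\xx(\Phi)=(\sgn V)^m\big(q^{n-m}X^{-1/2}\big)^{\val\det T}\int\Phi(w_1\cdots w_m\bn(b))\,\psi(-\tr Tb)\,db .
\]
A change of variables gives
\begin{equation}\label{eq:equiv}
\Wh_\xx(\bn(b)\Phi)=\psi(\tr Tb)\Wh_\xx(\Phi),\qquad \Wh_\xx(\bm(a)\Phi)=(-q)^{-n\val\det a}\Wh_{\xx a}(\Phi).
\end{equation}
At $X=1$ we have the Siegel--Weil sections $\Phi_\varphi(g)=\omega(g)\varphi(0)$. Fourier inversion gives
\begin{equation}\label{eq:SW}
\Wh_\xx(\Phi_\varphi)=(\sgn V\sgn V')^m\int_{\Emb(\bW_v,V')}\varphi(\iota\xx)\,d\iota ,
\end{equation}
where $d\iota$ is an invariant measure on the isometric embeddings, independent of $\xx$. For $m=n$ this defines our Haar measures on $\U(V)$ and $\U(\BV)$. They come from the self-dual measures on the Lie algebras, so the pro-$p$ radical of an Iwahori subgroup has volume $q^{-n(n+1)/2}$. Therefore
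\begin{equation}\label{eq:volK}
\vol K=q^{-n(n+1)/2}(q+1)^e(q^2-1)^{(n-e)/2},\qquad \langle d_{\JB}\rangle\vol\BK=(-1)^{n-1}\vol K .
\end{equation}
For the second formula, use Proposition \ref{prop:vol}, and note that $e\equiv n\bmod 2$ and that passing to $\BV$ replaces $e$ by $2-e$.

\begin{definition}\label{def:den}
\begin{enumerate}
\item A \emph{type} is an element of $\TT^m$. A \emph{supersingular type} of index $j\in\JJ$ is a $\widetilde W$-translate of $(j,\alpha')$ if $n\mid j$, and of $(j,j,\alpha')$ if $n\nmid j$, where $\alpha'$ has entries in $\TT$. For a type put $\ell_\alpha=\prod_i\ell_{\alpha_i}$. For a supersingular type put $\ell_\alpha=s_j\prod_{\alpha_i\in\TT}\ell_{\alpha_i}$.
\item For $Q\in R_n$ put $[Q]=Q(\one)+\epsilon\langle Q\rangle$. For $\alpha$ of either kind and $P\in R_{n-m}$, let $\Phi_{\alpha,P}$ be the $\Gamma_\alpha$-fixed section with
\[
\Phi_{\alpha,P}(w)=\chi_\alpha(w)\,[\ell_{w\alpha}P]\qquad(w\in\widetilde W).
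\]
It exists because $\langle\xi Q\rangle=Q(\one)$, and it satisfies $w\Phi_{\alpha,P}=\chi_\alpha(w)\Phi_{w\alpha,P}$.
\item Let $\pDen_{\alpha,P}(\xx)$ be the coefficient of $-\epsilon$ in $\Wh_\xx(\Phi_{\alpha,P})$. For a type $\alpha$, the constant coefficient is $P(\one)\Den_\alpha(\xx)$, where $\Den_\alpha(\xx)=\Wh_\xx(\Phi_{1_\alpha})$.
\end{enumerate}
\end{definition}

We also allow $\xx$ to consist of a basis of $\bW_v$ together with some zero entries. Then $\Wh_\xx(\Phi)$ is defined by restricting $\Phi$ to the group $G_m$ of the nonzero entries. A zero entry of type $t\in\TT$ has the same effect as a factor $\ell_t$ in $P$. Formulas \eqref{eq:equiv} still hold for all $b$, and for those $a$ which add a multiple of a zero entry to another entry. Indeed, the new elements lie in a unipotent subgroup of the Siegel parabolic normalized by $G_m$.

\begin{definition}
A \emph{chain} is an increasing family $L=(L_t)_{t\in\TT}$ of lattices in $\bW_v$ with $L_{t+2n}=\pi^{-1}L_t$. Put $\mathrm{gr}_jL=L_{j+1}/L_{j-1}$.
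\begin{enumerate}
\item The chain $L$ is \emph{integral} if $(L_t,L_{-t})\subset O_F$ for all $t$.
\item An integral chain is \emph{regular} if $\dim\mathrm{gr}_jL\le1$ for all $j$, and the pairing $\mathrm{gr}_jL\times\mathrm{gr}_{-j}L\to\pi^{-1}O_F/O_F$ is nonzero whenever both factors are nonzero.
\end{enumerate}
\end{definition}

Every chain has the form $L(\xx,\alpha)_t=\sum_i\pi^{\lceil(\alpha_i-t)/2n\rceil}O_Fx_i$. By \eqref{eq:gens} and \eqref{eq:equiv}, the numbers $\Den_\alpha(\xx)$ and $\pDen_{\alpha,P}(\xx)$ depend only on $L=L(\xx,\alpha)$, and they vanish unless $L$ is integral. We denote them also by $\Den(L)$ and $\pDen_P(L)$. A chain is contained in only finitely many integral chains.

\begin{lemma}\label{lem:witt}
The map $\iota\mapsto(\iota^{-1}\Lambda_t)_t$ is a bijection from $K\backslash\Emb(\bW_v,V)$ to the set of regular chains.
\end{lemma}
\begin{proof}
An integral chain is regular exactly when $\mathrm{gr}\,L$ has an isometric injection into $\mathrm{gr}\,\Lambda$. Such an injection is unique up to $K$. We lift both statements by successive approximation. Say that a map of chains has degree $k$ if it lowers indices by $2k$. A lift $\iota$ of a graded injection has a left inverse $\varrho$ of degree $0$. If $\iota^*\iota$ differs from the hermitian form by $S$ of degree $k\ge1$, then replacing $\iota$ by $\iota-\frac12\varrho^*S$ raises this degree. Suppose $\iota$ and $\iota+Z$ are isometries, with $Z$ of degree $k\ge1$. The map
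\[
Y=Z\varrho-\varrho^*Z^*+\tfrac12\varrho^*(Z^*\iota-\iota^*Z)\varrho
\]
is skew-adjoint, and $(1+Y/2)(1-Y/2)^{-1}\in K$ carries $\iota$ to $\iota+Z$ up to degree $k+1$.
\end{proof}

\subsection{Reduction formulas for weighted representation densities}

Consider the following identities for a family of numbers $\CF_\alpha(\xx)$, where $j\in\JJ$. We display only the first one or two entries. The other entries are fixed and have types $\alpha'$ in $\TT$. The letter $\lambda$ runs over representatives of $O_F/\pi$.
\begin{enumerate}
\item[(R1)] If $n\mid j$ and $\val(x,x)\ge-j/n$, then $(\CF_{j+1}-\CF_{j-1})(x)=\CF_j(x)$.
\item[(R2)] If $n\nmid j$ and $(x,y)\in O_F$, then
\[
(\CF_{j+1,-j+1}-\CF_{j-1,-j+1}-\CF_{j+1,-j-1}+\CF_{j-1,-j-1})(x,y)=\CF_{j,-j}(x,y).
\]
\item[(R3)] If $n\nmid j$, then
\[
(\CF_{j+1,j+1}-\CF_{j-1,j+1})(x,y)-\sum_\lambda(\CF_{j+1,j-1}-\CF_{j-1,j-1})(x,y+\lambda x)=q\,\CF_{j,j}(x,y).
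\]
\end{enumerate}
In all three, $x$ may be zero. In (R2), $y$ may be zero as well.

\begin{proposition}\label{prop:anrel}
For fixed $P$, the family $\CF_\alpha(\xx)=\Wh_\xx(\Phi_{\alpha,P})$ satisfies \textup{(R1)--(R3)}.
\end{proposition}
\begin{proof}
We omit $P$ and $\alpha'$ from the notation. Suppose $n\mid j$. The open segment from $j-1$ to $j+1$ crosses one wall, at $j$. Let $\sigma$ be the reflection in it. The cosets $\Gamma_j/\Gamma_{j-1/2}$ are represented by $1$ and the $\bn(b)\sigma$ with $b\in\pi^{j/n}O_{F_0}/\pi^{j/n+1}O_{F_0}$. Since $\sigma\Phi_{j-1}=-q^{-1}\Phi_{j+1}$, the trace of $-\Phi_{j-1}$ is
\[
q^{-1}\sum_b\bn(b)\Phi_{j+1}-\Phi_{j-1}.
\]
This $\Gamma_j$-fixed section is determined by its values at sign changes $w'$ of the other coordinates. These are $\chi_{\alpha'}(w')[d_j\ell_{w'\alpha'}P]$. So the section is $\Phi_j$, and (R1) follows from \eqref{eq:equiv}.

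Suppose $n\nmid j$. The open square $(j-1,j+1)^2$ is cut by one wall, its diagonal. Let $\bm_\lambda$ correspond to $(x,y)\mapsto(x,y+\lambda x)$. The $\bm_\lambda$ and the transposition represent $\Gamma_{j,j}/\Gamma_{j+1/2,j-1/2}$. Hence
\[
\Psi=\Phi_{j+1,j+1}+q^2\Phi_{j-1,j-1}-\Phi_{j-1,j+1}-\sum_\lambda\bm_\lambda\Phi_{j+1,j-1}
\]
is $\Gamma_{j,j}$-fixed. It is determined by its values at $w=w'$, $w_2w'$ and $w_1w_2w'$. In each case $w\bm_\lambda w^{-1}$ is a unipotent element of the Siegel parabolic. So $\Psi(w)=\chi_{\alpha'}(w')[Q\ell_{w'\alpha'}P]$, where $Q$ is respectively
\[
d_j(\ell_{j+1}-q^2\ell_{j-1}),\qquad q(-q)^jd_jd_{-j},\qquad(-q)^{2j}d_{-j}(\ell_{-j+1}-q^2\ell_{-j-1}).
\]
Since $[\,\cdot\,]$ kills the multiples of $\rho_{\pm j}$, we get $\Psi=q\Phi_{j,j}$. This gives (R3). Translating by $w_2$ and dividing by $q(-q)^j$, we obtain
\[
q^{-2}\sum_\lambda w_2\bm_\lambda w_2^{-1}\Phi_{j+1,-j+1}-\Phi_{j-1,-j+1}-\Phi_{j+1,-j-1}+\Phi_{j-1,-j-1}=\Phi_{j,-j}.
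\]
Each $w_2\bm_\lambda w_2^{-1}$ is $\bn(b)$ for an integral off-diagonal $2\times 2$ matrix $b$. This gives (R2).
\end{proof}

\section{Unitary Shimura varieties and special cycles}

\subsection{The moduli space $\CM^{[\hh]}$}

Let $E'\supset E$ be the reflex field. We use the models of \cite[\S\S4--5]{RSZ} and \cite[\S6]{LMZ}, over the localization of $O_{E'}$ at the primes above $v$. The level is the stabilizer of a vertex lattice at the other places above $p$, and is sufficiently small away from $p$. Then $\CM^{[\hh]}$ is a regular flat projective scheme of dimension $n$. Up to prime-to-$p$ isogeny, it carries a CM abelian scheme $\CE$ and a self-dual periodic chain $(\CA_t)$ with transition maps supported at $v$. The eigenspaces of $\Lie\CE$ and $\Lie\CA_t$ have ranks $(0,1)$ at one embedding $\varphi_0$ of $E$, ranks $(1,n-1)$ at its conjugate, and ranks $(0,0)$ or $(1,n)$ elsewhere. Put
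\[
\CL_t=\mathcal Hom\big(H_1^{\mathrm{dR}}(\CE)_{\varphi_0},(\Lie\CA_t)_{\varphi_0}\big).
\]

We write $\CM$ and $\CN$ for the model and the Rapoport--Zink space of Iwahori level. Local statements are made after base change to $\breve O$ at a prime above $v$. Let $\CD_j\subset\CM$ be the zero locus of the transition map $a_j:\CL_{j-1}\to\CL_{j+1}$. By the local model \cite{RZ,Gor}, the special fiber is the strict normal crossings divisor $\sum_{j\in\JB}\CD_j$. Put $\CS_j=\CD_j\cap\CD_{-j}$; this is $\CD_j$ if $n\mid j$.

We recall the Dieudonn\'e theory of a point $z\in\CM(\BF)$; compare \cite{KR1,Cho1,Mul}. Let $B_t$ be the $\varphi_0$-component of the module of $O_F$-linear maps between the Dieudonn\'e modules of $\CE$ and $\CA_t$. Let $A_t\subset B_t$ consist of the maps preserving the Hodge filtration, so that $B_t/A_t=\CL_t|_z$. These are two complete lattice chains in one space of dimension $n$. The $2f$-th power $\tau$ of Frobenius acts on this space, and $A_t^\tau=\Hom_{O_F}(\CE[v^\infty],\CA_t[v^\infty])$. The hermitian form on homomorphisms extends to a pairing $\{\ ,\ \}$, linear in the first variable and semilinear for the $q$-Frobenius in the second. With $A^\#=\{x:\{x,A\}\subset\breve O\}$, we have
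\begin{equation}\label{eq:dual}
B_t=A_{-t}^\#,\qquad \tau A_t=B_{-t}^\# .
\end{equation}

\begin{lemma}\label{lem:points}
Let $z\in\CM(\BF)$.
\begin{enumerate}
\item If $z\in\CD_j$, then $\{A_{j+1},A_{-j+1}\}\subset\breve O$. If $z\notin\CD_j$, then $\{x,y\}\notin\breve O$ for all $x\in A_{j+1}\setminus A_{j-1}$ and $y\in A_{-j+1}\setminus A_{-j-1}$.
\item If $z\in\CS_j$, then $A_{j+1}=B_{j-1}$ is $\tau$-stable, and $z$ is supersingular.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z\in\CD_j$, then $A_{j+1}=B_{j-1}$. Otherwise $A_{j+1}\cap B_{j-1}=A_{j-1}$. Now (1) follows from \eqref{eq:dual}. By \eqref{eq:dual} again, $z\in\CD_{-j}$ means $\tau A_{j+1}=B_{j-1}$, which gives (2).
\end{proof}

\subsection{Special cycles}

Let $\CH_t=\underline{\Hom}_{O_E}(\CE,\CA_t)\otimes\BZ_{(p)}$. It is a disjoint union of finite unramified schemes over $\CM^{[\hh]}$. By Grothendieck--Messing theory, away from the zero section it is \'etale locally a Cartier divisor, with normal bundle $\CL_t$. It therefore has Gysin maps $\CH_t^!$, which commute with each other and with proper pushforward \cite{Ful,Vis}.

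\begin{definition}\label{def:cycles}
Fix a compact open $K^v$-stable set $\Omega$ of isometric embeddings $\bW\otimes\BA_f^v\to\bV\otimes\BA_f^v$. At each other place above $p$, we take $\Omega$ to be the condition that a fixed lattice maps into the vertex lattice.
\begin{enumerate}
\item For $L=L(\xx,\alpha)$, the scheme $\CZ(L)=\CZ_\alpha(\xx)$ parametrizes points of $\CM^{[\hh]}$ together with an isometry $\iota:\bW\to\Hom^0_E(\CE,\CA_t)$ which lies in $\Omega$ and maps each $L_t$ to $\Hom(\CE[v^\infty],\CA_t[v^\infty])$.

By weak approximation we may take $\xx$ in $\bW$, spanning the fixed lattices at the other places above $p$. Then $\CZ(L)$ is open and closed in the fiber product of the $\CH_{\alpha_i}$. We give it the class $\CH_{\alpha_1}^!\cdots\CH_{\alpha_m}^![\CM^{[\hh]}]$. This class depends only on $L$, since it is the part of dimension $n-m$ of $c(\bigoplus\CL_{\alpha_i})\cap s(\CZ(L),\CM^{[\hh]})$ \cite[\S6.1]{Ful}.

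\item The $\CL_t$ have a common generic fiber. Fix an integrable adelic metric on it at the places not above $v$, compatibly with change of $\hh$. One such choice is given by the Hodge metrics and the N\'eron models. The model $\CL_t$ completes this to an adelic line bundle $\widehat\CL_t$. For $P\in R_{n-m}$ put
\[
\hgt_P(\CZ)=\frac{\widehat\deg\,(P(\widehat\CL_t)\cdot[\CZ])}{[E':E]\log q^2}.
\]
Here $\xi=\widehat\CL_{t+2n}-\widehat\CL_t$ is the class of the fiber above $v$. A zero entry of type $t\in\TT$ is read as a factor $\ell_t$ of $P$.
\end{enumerate}
\end{definition}

The generic fiber of $\CZ(L)$ has the expected dimension. So only vertical rational equivalences occur, and the height is well defined. By \eqref{eq:dual}, $\CZ(L)$ is empty unless $L$ is integral. The map $\CM\to\CM^{[\hh]}$ is proper and generically finite of degree $[K^{[\hh]}:K]$. By the projection formula,
\begin{equation}\label{eq:level}
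\vol(K^{[\hh]})\,\hgt_P(\CZ_\alpha(\xx))\ \text{ is unchanged when $\hh$ is enlarged.}
\end{equation}
From now on we work on $\CM$.

\begin{lemma}\label{lem:transv}
Let $z\in\CM(\BF)$ and $J=\{j\in\JB:z\in\CD_j\}$. For some of the $j\notin J$, let $x_j$ be a point of $\CH_{j+1}\setminus\CH_{j-1}$ above $z$. Then the equations of $\CH_{j+1}$ at the $x_j$, together with the $a_j$ for $j\in J$, are part of a regular system of parameters at $z$.
\end{lemma}
\begin{proof}
We have $x_j\in A_{j+1}\setminus B_{j-1}$. Complete these vectors to a family $x_j\in B_{j+1}\setminus B_{j-1}$, $j\in\JB$, with $x_j\in A_{j+1}$ whenever $j\notin J$. The local model parametrizes compatible quotient lines $\CL_t$ of the $B_t$. These are described by the $a_j$ and by the images $y_j\in\CL_{j+1}$ of the $x_j$, subject only to $\prod a_j=\pi$. Trivialize the lines by $y_j=1$ for $j\in J$ and $a_j=1$ for $j\notin J$. The remaining $a_j$ and $y_j$ form a regular system of parameters. By Grothendieck--Messing theory, $y_j$ is the equation for lifting $x_j$ modulo $(\fm^2,\pi)$.
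\end{proof}

\subsection{Reduction formulas for special cycles}

Fix $j\in\JJ$, and write $a=a_j$ and $b=a_{-j}$. Brackets $[\lambda]$ denote Teichm\"uller representatives in this subsection.

\begin{lemma}\label{lem:raynaud}
There are a line bundle $\CU$ on $\CM$, isomorphisms
\[
\CO(\CD_j)\simeq\CO(q\CD_{-j})\otimes\CU^{q^2-1},\qquad \CU|_{\CD_j}\simeq\CL_{j-1}|_{\CD_j},
\]
and, functorially in $x\in\CH_{j+1}(S)$, sections $u_x\in\Gamma(S,\CU)$ such that
\[
au_x=b^qu_x^{q^2},\qquad u_y=[\lambda]u_x\iff y-\lambda x\in\CH_{j-1}(S).
\]
\end{lemma}
\begin{proof}
The groups $G=\ker(\CA_{j-1}\to\CA_{j+1})$ and $G'=\CE[v]$ are $\BF_{q^2}$-vector space schemes of order $q^2$ over a flat $\breve O$-scheme. We use the following facts from \cite[\S1]{Ray}. The algebra of $G$ is generated by its eigenspaces $I_i$, $i\in\BZ/2f$, for the fundamental characters, and these are line bundles. Multiplication and comultiplication give maps $\mu_i:I_{i-1}^{p}\to I_i$ and $\nu_i:I_i\to I_{i-1}^{p}$ whose composite is $p$ times a unit. The cokernel of $\mu_i$ is the $i$-th eigenspace of the cotangent space of $G$. We number the characters so that $i=0$ corresponds to $\varphi_0$.

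Thus $\operatorname{div}\mu_i$ is the divisor of the determinant of $(\Lie\CA_{j-1})_i\to(\Lie\CA_{j+1})_i$. On each eigenspace of de Rham homology the determinant is $p$ times a unit. At $i=f$, the Hodge filtration of $\CA_t$ is dual to $(\Lie\CA_{-t})_0$. Using primes for $G'$, we find:
\begin{itemize}
\item $\operatorname{div}\mu_0=\CD_j$, and $\mu_0'$ is invertible;
\item $\operatorname{div}\nu_f=\CD_{-j}$, and $\nu'_f$ is invertible;
\item for $i\ne0,f$, either $\mu_i,\mu_i'$ are both invertible or $\nu_i,\nu_i'$ are both invertible.
\end{itemize}
A linear homomorphism $G'\to G$ induces maps $u_i:I_i\to I_i'$ with $u_i\mu_i=\mu_i'u_{i-1}^p$ and $\nu_i'u_i=u_{i-1}^p\nu_i$. Use the invertible maps as identifications. Then $u_i=u_{i-1}^p$ for $i\ne0,f$, while $u_f=bu_0^q$ and $au_0=u_f^q$. So the homomorphism is determined by the section $u_0$ of $\CU=I_0^{-1}\otimes I_0'$, and we obtain the first isomorphism. On $\CD_j$, the bundle $I_0$ is dual to $(\Lie\CA_{j-1})_0$. This gives the second isomorphism, because $\CE$ is locally constant over $\breve O$.

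For $x\in\CH_{j+1}(S)$, the map $\pi x:\CE[v^\infty]\to\CA_{j-1}[v^\infty]$ restricts to a homomorphism $G'\to G$. This restriction is linear in $x$, and it vanishes exactly when $x\in\CH_{j-1}(S)$. Let $u_x$ be its component $u_0$.
\end{proof}

The two isomorphisms say that $r_j$ restricts to zero on $\CD_j$. Hence
\begin{equation}\label{eq:taut}
\hgt_P=0\quad\text{for }P\in\mathfrak a .
\end{equation}
Let $\Delta_j\subset\CH_{j+1}$ be the closed subscheme $a=b^qu_x^{q^2-1}$. On the zero section it is $\CD_j$.

\begin{lemma}\label{lem:equation}
Away from the zero section, $\CH_{j+1}=\CH_{j-1}+\Delta_j$ as \'etale local Cartier divisors. At a closed point $x$ above $z\in\CD_j$, let $u\in\widehat\CO_{\CM,z}$ be any lift of $u_x$. Then $\CH_{j-1}$ and $\Delta_j$ have equations $u$ and $g=a-b^qu^{q^2-1}$, and $g\equiv a\bmod\fm^2$.
\end{lemma}
\begin{proof}
Let $h$ and $h'$ be the equations of $\CH_{j+1}$ and $\CH_{j-1}$ at $x$. By Lemma \ref{lem:raynaud}, $h\mid ug$ and $(h')=(h,u)$. If $a$ is a unit, then exactly one of $u$ and $g$ is a unit, and the first claim is clear.

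Let $a\in\fm$. Since $ug\in\fm$, we have $bu\in\fm$. Hence $g\equiv a\bmod\fm^2$, and $g$ is a prime element. If $u$ is a unit, it follows that $(h)=(g)$. If not, then $x$ lies on $\CH_{j-1}$. Modulo $h'^2$, the obstruction to lifting $x$ to $\CA_{j+1}$ is $a$ times the obstruction for $\CA_{j-1}$. So $h\in(ah',h'^2)\subset\fm h'$. By Nakayama's lemma $(h')=(u)$. The nonunit $h/h'$ then divides $g$, so $(h)=(ug)$.
\end{proof}

In particular $\CH_{j}:=\CH_{j+1}\times_\CM\CS_j$ is \'etale over $\CS_j$, and the same holds for $\CH_{-j}$. For a supersingular type $\alpha$ of index $j$, we define $\CZ_\alpha(\xx)$ as before inside the fiber product of the $\CH_{\alpha_i}$. Its class is obtained from $[\CS_j]$ by \'etale pullback for the entries with $\alpha_i\in\JJ$, and by Gysin maps for the others.

\begin{proposition}\label{prop:georel}
For fixed $P$, the family $\CF_\alpha(\xx)=\hgt_P(\CZ_\alpha(\xx))$ satisfies \textup{(R1)--(R3)}.
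\end{proposition}
\begin{proof}
Taking the difference between the types $j+1$ and $j-1$ amounts to applying $\Delta_j^!$, also for a zero entry. So it suffices to prove identities of cycle classes in the variables $x,y$, and then to apply the remaining Gysin maps.

For (R2), consider a closed point $(x,y)$ of $\Delta_j\times_\CM\Delta_{-j}$ at which $(x,y)$ is integral. If $a$ were a unit, then $b$, $u_x$ and $u_y$ would be units, contrary to Lemma \ref{lem:points}(1). Hence $a\in\fm$, and then $b\in\fm$. The equations $a-b^qu_x^{q^2-1}$ and $b-a^qu_y^{q^2-1}$ generate the ideal $(a,b)$. Conversely, $(x,y)$ is integral on all of $\CH_j\times_{\CS_j}\CH_{-j}$. So the relevant part of $\Delta_j\times_\CM\Delta_{-j}$ is this scheme, and the intersection is proper. This proves (R2). The same argument with $y=\pi^{j/n}x$ and $b=a$ proves (R1). Likewise $\CD_{-j}^![\Delta_j]=[\CH_j]$.

For (R3), let $C$ be the normalization of a component of $\Delta_j$, with universal homomorphism $x$. Let $C'$ be a connected component of $\CH_{j+1}\times_\CM C$, with universal homomorphism $y$. Let $C'_\lambda\subset C'$ be the locus $y-\lambda x\in\CH_{j-1}$. It is the zero scheme of $u_y-[\lambda]u_x$. Give $C'$ and $C'_\lambda$ the classes $\CH_{j+1}^![C]$ and $\CH_{j-1}^![C]$. We must show that the class of $C'$, minus the sum of the classes of the $C'_\lambda$, is $q$ times the pullback of $\CD_{-j}^![C]$. Since $a=b^qu_x^{q^2-1}$ on $C$, we have
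\begin{equation}\label{eq:factor}
au-b^qu^{q^2}=-b^q\prod_\lambda(u-[\lambda]u_x)
\end{equation}
for any local section $u$ of $\CU$. As $C$ is normal, there are two cases.

Suppose that $C'$ is locally a Cartier divisor in $C$. Where $a$ vanishes, take for $u$ a lift of $u_y$. By Lemma \ref{lem:equation}, \eqref{eq:factor} factors the equation of $C'$ into $b^q$ and the equations of the $C'_\lambda$. Where $a$ is a unit, so are $b$ and $u_x$. There exactly one $C'_\lambda$ is nonempty, and it equals $C'$. This proves the claim in the first case.

Suppose that $C'$ is \'etale over $C$. Its class is $c_1(\CL_{j+1})$. The class of $C'_\lambda$ is $c_1(\CL_{j-1})$ if $u_y-[\lambda]u_x$ vanishes identically, and $c_1(\CU)$ otherwise. If $a=0$ on $C$, these two classes are equal. If $a\ne0$, then by \eqref{eq:factor} exactly one of the sections vanishes identically. In both situations the difference in question is
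\[
c_1(\CL_{j+1})-c_1(\CL_{j-1})-(q^2-1)c_1(\CU)=q\,c_1(\CO(\CD_{-j})).\qedhere
\]
\end{proof}

Let $L$ be a regular chain and $I=\{j\in\JB:\mathrm{gr}_jL\ne0\}$. It has a basis $(x_j)_{j\in I}$ with $x_j$ of type $j+1$. For $S\subset I$, let $L^S\supset L$ be obtained by giving $x_j$ the type $j-1$ for $j\in S$. Define the formal combination $L^\circ=\sum_S(-1)^{|S|}L^S$.

\begin{proposition}\label{prop:flat}
The class $[\CZ(L^\circ)]$ is the fundamental class of a regular scheme, flat over $\breve O$.
\end{proposition}
\begin{proof}
The class is $\prod_{j\in I}\Delta_j^![\CM]$, restricted to the part of the fiber product of the $\Delta_j$ lying in $\CZ(L)$. By Lemmas \ref{lem:transv} and \ref{lem:equation}, this scheme is regular of codimension $m$, and it meets each $\CD_j$ with $j\notin I$ transversally.

Suppose it has a vertical component $Z$. Let $J=\{j:Z\text{ maps to }\CD_j\}$. Then $\emptyset\ne J\subset I$. Since $L$ is regular, Lemma \ref{lem:points}(1) gives $J\cap-J=\emptyset$. Let $L'$ be the largest chain with $Z\subset\CZ(L')$. At a general closed point $z$ of $Z$ we have $L'_t=\iota^{-1}A_t$, and $z$ lies on $\CD_j$ only for $j\in J$. If $x\in L'_{j+1}\setminus L'_{j-1}$, then $u_x\ne0$ at $z$, so $a_j=a_{-j}^qu_x^{q^2-1}$ there. This forces $j\notin J$. It also leaves at most $q^2-1$ values for $u_x$, so $\dim\mathrm{gr}_jL'=1$. Lemma \ref{lem:transv} now gives $m+|J|$ members of a regular system of parameters which vanish on $Z$. This is a contradiction.
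\end{proof}

\subsection{Supersingular strata}

Consider the preimage of $\CS_j$ in $\CN$. By Lemma \ref{lem:points}(2), the lattice $A_{j+1}^\tau$ at each of its points is a $\U(\BV)$-translate of $\Lambda_j$. This lattice is locally constant, because $\CH_j$ is \'etale over $\CS_j$. Let $\CS_j^\circ$ be the open and closed part where it equals $\Lambda_j$. It is smooth, and it is projective since the quasi-isogenies on it are bounded.

For $x\in\BV$, let $z_t(x)$ be the class on $\CS_j^\circ$ of the divisor $\CZ_t(x)\subset\CN$ of type $t$, with $z_t(0)=c_1(\CL_t)$.

\begin{proposition}\label{prop:fourier}
Let $C\to\CS_j^\circ$ be a smooth projective connected curve. Then $\zeta_t(x)=\deg_Cz_t(x)$ is a Schwartz function on $\BV$, and $\widehat{\zeta_t}=-q^t\zeta_{-t}$.
\end{proposition}
\begin{proof}
Let $i<t<i'$, with $i$ and $i'$ consecutive in $\pm j+2n\BZ$. At every point of $C$,
\[
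\Lambda_i\otimes\breve O=A_{i+1}\subset A_t\subset B_t\subset B_{i'-1}=\Lambda_{i'}\otimes\breve O .
\]
Put $\bar\Lambda=\Lambda_{i'}/\Lambda_i$, $Q=q^2$ and $k=(t-1-i)/2$. On $C$ there is an isogeny $\CA_t[v^\infty]\to\Lambda_{i'}\otimes\CE[v^\infty]$. The images of the Hodge filtration and of de Rham homology at $\varphi_0$ are subbundles $M\subset M'$ of $\bar\Lambda\otimes\CO_C$. They have ranks $k$ and $k+1$, their fibers are the images of $A_t$ and $B_t$, and $M'/M=\CL_t$. By \eqref{eq:dual}, also $\tau M\subset M'$.

The function $\zeta_t$ is supported on $\Lambda_{i'}$. For $x\in\Lambda_{i'}$, the pullback of $\CZ_t(x)$ to $C$ is the scheme $\{x\in M\}$. Indeed, the two have the same points. On a square-zero thickening of the pullback, the crystalline lift of $x$ maps to the constant section $x$, and the obstruction is the image of this section in $M'/M$. So $\zeta_t$ descends to $\bar\Lambda$, and $\widehat{\zeta_t}$ is supported on $\Lambda_{-i}$, as is $\zeta_{-t}$.

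Regard $y\in\Lambda_{-i}$ as a linear form on $\bar\Lambda$, and let $\bar\psi$ be the nontrivial character of $\BF_Q$ induced by $\psi$. Since $\vol\Lambda_i=q^i$, we must prove
\begin{equation}\label{eq:finite}
\sum_{x\in\bar\Lambda}\zeta_t(x)\bar\psi(y(x))=-Q^kq\,\zeta_{-t}(y).
\end{equation}
By \eqref{eq:dual}, $M'$ and $\tau M$ are the annihilators of the $q$-Frobenius pullbacks of the two bundles attached to $-t$. Hence $q\zeta_{-t}(y)$ is the degree of the divisor $D$ of $y|_{M'}$ if this form is nonzero, and it is $-\deg(M'/\tau M)$ otherwise.

On the total space of $M$, consider the sections $\theta_\lambda(u)=\lambda u-\tau u$ of $M'$, for $\lambda\in\BA^1$. Their zero schemes form a proper family over $\BA^1$. The zero scheme of $\theta_1$ is the disjoint union of the schemes $\{x\in M\}$, and $x$ contributes $\zeta_t(x)$ to its localized Euler class \cite[\S14.1]{Ful}. The section $\theta_0$ is a regular section of $\tau M$, vanishing on $C$ with multiplicity $Q^k$. By conservation of number,
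\[
\sum_x\zeta_t(x)=Q^k\deg(M'/\tau M).
\]
This proves \eqref{eq:finite} if $y|_M=0$. Indeed, in that case either $y|_{M'}=0$ or $M'/\tau M\simeq\CO(-D)$.

Now let $y|_M\ne0$. Put $M''=\ker(y|_{M'})$, and let $Y_c$ be the fiber of $y:M\to\BA^1$ over $c$. Then $Y_0=Y_0'+M|_D$ for an effective divisor $Y'_0$. The image of $\theta_1$ in $M'/M''\simeq\CO(-D)$ has divisor $Y_0'+\sum_{c\in\BF_Q^\times}Y_c$. Hence $N(c)=\sum_{y(x)=c}\zeta_t(x)$ is the Euler number of $(M'',\theta_1)$ on $Y_c$ for $c\ne0$, and on $Y_0'$ for $c=0$.

The section $\theta(u)=y(u)^{Q-1}u-\tau u$ takes values in $M''$ everywhere, and its zero scheme is proper over $\BA^1$ via $y$. So its Euler number $N$ on $Y_c$ is independent of $c$. For $c\in\BF_Q^\times$ we have $\theta=\theta_1$ on $Y_c$, so $N(c)=N$. On $Y_0'$ we have $\theta=\theta_0$, and all $\theta_\lambda$ take values in $M''$. So $Y'_0$ contributes $N(0)$ to $N$. The divisor $M|_D$ contributes $Q^k\deg D$. Thus $N(0)=N-Q^k\deg D$, which gives \eqref{eq:finite}.
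\end{proof}

Let $\bV'$ be the totally definite space which is $\BV$ at $v$ and agrees with $\bV$ at the other finite places. By \cite[Ch.~6]{RZ} and \cite[\S\S5--6]{LMZ}, the completion of $\CM$ along its supersingular locus is a finite union of copies of
\[
\U(\bV')(E_0)\backslash\big(\CN\times\U(\bV)(\BA_f^v)/K^v\big),
\]
compatibly with special cycles. The same holds at level $\hh$.

\begin{proposition}\label{prop:ss}
There is a constant $\kappa=\kappa(\bW,\Omega)$ such that
\[
\vol(K)\,\hgt_P(\CZ_\alpha(\xx))=\kappa\,\pDen_{\alpha,P}(\xx)
\]
for all supersingular types $\alpha$, with zero entries allowed. For such $\alpha$, the section $\Phi_{\alpha,P}$ is $\epsilon$ times a Siegel--Weil section of $\BV$.
\end{proposition}
\begin{proof}
Let $\alpha$ have index $j$. For a tuple $\yy$ in $\BV$, put
\[
\varphi_\alpha(\yy)=\prod_{\alpha_i\in\JJ}1_{\Lambda_{\alpha_i}}(y_i)\cdot\deg_{\CS_j^\circ}\Big(P\cdot\prod_{\alpha_i\in\TT}z_{\alpha_i}(y_i)\Big).
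\]
By Witt's theorem, the embeddings $\bW\to\bV'$ form at most one orbit. Let $H$ be a stabilizer. Unfolding the uniformization gives
\begin{equation}\label{eq:unfold}
\hgt_P(\CZ_\alpha(\xx))=\frac{\kappa_0}{\vol\BK_j}\int_{\Emb(\bW_v,\BV)}\varphi_\alpha(\iota\xx)\,d\iota .
\end{equation}
Here $\kappa_0$ depends only on $(\bW,\Omega)$. It is a positive multiple of $\vol(H(E_0)\backslash H(\BA_f))\vol(\Omega)$, and it is $0$ if there is no embedding.

Take $\bW=0$. Then \eqref{eq:unfold} says that $\deg_{\CS_j^\circ}(Q)/\vol\BK_j$ is a fixed multiple of $\hgt_{s_jQ}(\CM)$. By \eqref{eq:taut} and Lemma \ref{lem:span}, it is a fixed multiple of $\langle s_jQ\rangle$. The points of $\CN$ lying on all the $\CD_i$ correspond to the complete self-dual lattice chains in $\BV$. So the degree is $[\BK_j:\BK]$ when $s_jQ=d_{\JB}$. By \eqref{eq:volK},
\begin{equation}\label{eq:chern}
\frac{\deg_{\CS_j^\circ}(Q)}{\vol\BK_j}=(-1)^{n-1}\frac{\langle s_jQ\rangle}{\vol K}.
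\end{equation}

We have $\CZ_t(\pi x)=\CZ_{t+2n}(x)$ and $\sgn\BV=(-1)^{t+1}$. So Proposition \ref{prop:fourier} and \eqref{eq:weyl} give $\omega(w)\varphi_\alpha=\chi_\alpha(w)\varphi_{w\alpha}$ for all $w\in\widetilde W$. If $\varphi_\alpha(\yy)\ne0$, the divisors involved meet at a point of $\CS_j^\circ$, and \eqref{eq:dual} gives $\val(y_i,y_k)\ge-\lceil(\alpha_i+\alpha_k)/2n\rceil$. The same holds for every $w\alpha$. By \eqref{eq:gens}, $\varphi_\alpha$ is therefore $\Gamma_\alpha$-fixed. Comparing values on $\widetilde W$ by means of \eqref{eq:chern}, we get
\[
\frac{\epsilon\,\Phi_{\varphi_\alpha}}{\vol\BK_j}=(-1)^{n-1}\frac{\Phi_{\alpha,P}}{\vol K}.
\]
The proposition now follows from \eqref{eq:SW} and \eqref{eq:unfold}, with $\kappa=(-1)^{n-m}\kappa_0$.
\end{proof}

\section{Heights and intersection numbers of special cycles}

In this section we prove Theorems \ref{thm:main} and \ref{thm:local}. By \eqref{eq:level} we may work at Iwahori level. Put
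\[
D_P(L)=\vol(K)\,\hgt_P(\CZ(L))-\kappa\,\pDen_P(L).
\]
It vanishes if $L$ is not integral or if $P\in\mathfrak a$. By Propositions \ref{prop:anrel}, \ref{prop:georel} and \ref{prop:ss}, it satisfies (R1)--(R3) with right sides $0$. The same is true of $\Den(L)$.

\begin{lemma}\label{lem:induct}
Let $\CF$ be a function on chains which satisfies \textup{(R1)--(R3)} with right sides $0$. If $L$ is integral but not regular, and $\CF(L')=0$ for all $L'\supsetneq L$, then $\CF(L)=0$.
\end{lemma}
\begin{proof}
Let $j$ be an index at which regularity fails. If $n\mid j$, then $\mathrm{gr}_jL$ contains a nonzero isotropic vector, and we use (R1). If $n\nmid j$, we use (R3) when $\dim\mathrm{gr}_jL\ge2$, and (R2) when the pairing vanishes. In each case, for a suitable basis, the first term of the identity is $\CF(L)$ and the other terms belong to larger chains.
\end{proof}

\subsection{Cycles of full rank}

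\begin{proposition}\label{prop:full}
Let $m=n$.
\begin{enumerate}
\item If $\bW_v\simeq\BV$, then $D_1=0$.
\item There is a constant $c_0$ such that $\pDen_1(L)=c_0\Den(L)$ for all chains $L$ in $V$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (1) there are no regular chains, by Lemma \ref{lem:witt}. So Lemma \ref{lem:induct} gives the claim by descending induction on $L$.

In (2), the right sides of (R1)--(R3) vanish for $\pDen_1$, by \eqref{eq:SW} and the last statement of Proposition \ref{prop:ss}. The regular chains are all isometric to $(\Lambda_t)$, and $\Den$ is nonzero on them. Choose $c_0$ so that the identity holds for these chains, and use Lemma \ref{lem:induct} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose global data with the given completion at $v$, and take $\bW=\bV'$ and $\Omega\ne\emptyset$. Then $\kappa=\kappa_0>0$. The unfolding used for \eqref{eq:unfold} gives $\hgt_1(\CZ_\alpha(\xx))=\kappa_0\CI_\alpha^\hh(\xx)$ at every level $\hh$. Now apply Proposition \ref{prop:full}(1) and \eqref{eq:level}.
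\end{proof}

If $m=n$ and $\bW_v\simeq V$, then the cycles are empty and $\kappa=0$. So Theorem \ref{thm:main} holds for $m=n$, with $c=0$.

\subsection{Cycles of lower rank}
Assume now that $m<n$.

\begin{proposition}\label{prop:vertical}
If $P(\one)=0$, then $D_P=0$.
\end{proposition}
\begin{proof}
We use descending induction on $L$, for all such $P$ at once. By Lemma \ref{lem:induct} we may assume that $L$ is regular. Let $I=\{j\in\JB:\mathrm{gr}_jL\ne0\}$, so that $|I|=m$. By Lemma \ref{lem:span} we may assume that $P=d_J$ with $|J|=n-m$.

If $J\cap-J\ne\emptyset$, then some $s_j$ divides $P$, and (R1) or (R2) with zero vectors gives $D_P(L)=0$. Otherwise no $j\in J$ is divisible by $n$. If there is $j\in J\cap I$, then (R3) with $x=0$ gives $D_P(L)=q^2D_P(L^{\{j\}})=0$. If there is none, then $J=\JB\setminus I$, and any $j\in J$ has $-j\in I$. In that case (R2) with $x=0$ gives $D_P(L)=D_P(L^{\{-j\}})=0$.
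\end{proof}

Hence $D_P(L)=P(\one)D(L)$ for a function $D$, which we extend linearly to combinations of chains. Let $1_L$ be the characteristic function of the set of $\iota\in\Emb(\bW_v,V)$ with $\iota L_t\subset\Lambda_t$ for all $t$. If $L$ is regular, then $1_{L^\circ}$ is the characteristic function of the $K$-orbit $O_L$ of Lemma \ref{lem:witt}. By \eqref{eq:SW}, $\Den(L^\circ)=\vol O_L$.

\begin{proposition}\label{prop:trace}
Let $L_1,L_2$ be regular chains such that $O_{L_1}$ and $O_{L_2}$ lie in one orbit of some $K^{[\hh]}$. Then $D(\Theta)=0$, where $\Theta=L_1^\circ/\vol O_{L_1}-L_2^\circ/\vol O_{L_2}$.
\end{proposition}
\begin{proof}
Choose $\beta\in\TT_\hh^{n-m}$. We show that both terms of $D_{\ell_\beta}(\Theta)$ vanish. The average of $1_\Theta$ over $K^{[\hh]}$ is zero. Push $[\CZ(\Theta)]$ forward to level $\hh$, keeping the isometry $\iota$ as part of the data. On the generic fiber, the multiplicity of the pushforward at a point is a sum $\sum_{k\in K^{[\hh]}/K}1_\Theta(k^{-1}\iota_v)$, which is $0$. By Proposition \ref{prop:flat}, the pushforward has no vertical components. So it is zero as a cycle, and $\hgt_{\ell_\beta}(\CZ(\Theta))=0$.

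For the analytic term, fix a basis $\xx$ of $\bW_v$ with Gram matrix $T$, and write $\Theta=\sum_kc_kL(\xx g_k,\alpha_k)$ with $g_k\in\mathrm{GL}_m(F)$. Consider the section
\[
\Psi=\sum_kc_k(-q)^{n\val\det g_k}\,\bm(g_k)\Phi_{(\alpha_k,\beta),1}
\]
on $G_n$. By \eqref{eq:equiv}, it suffices to show that $\Wh_{(\xx,0)}(\Psi)=0$. Let $\mathcal T$ be a small compact open neighborhood of $T$. If $\xx'$ has Gram matrix in $\mathcal T$, then $\Theta'=\sum_kc_kL(\xx'g_k,\alpha_k)$ is isometric to $\Theta$. We claim that
\begin{equation}\label{eq:claim}
\Wh_{(\xx',\yy)}(\Psi)=0\quad\text{for every basis $(\xx',\yy)$ of $V$ or $\BV$ with $(\xx',\xx')\in\mathcal T$.}
\end{equation}

For $V$, Proposition \ref{prop:full}(2) and \eqref{eq:SW} show that the left side is
\[
(1-c_0\epsilon)\int_{\U(V)}1_{\Theta'}(g)\,1_\beta(g\yy)\,dg .
\]
This vanishes because $1_\beta$ is $K^{[\hh]}$-invariant. For $\BV$, we may assume by approximation that $(\xx',\yy)$ lies in $\bV'$ and is small at the other places above $p$. By Proposition \ref{prop:full}(1), the left side is then a multiple of $\sum_kc_k\hgt_1(\CZ_{(\alpha_k,\beta)}(\xx'g_k,\yy))$, for a nonempty set $\Omega$. This is the degree of an open and closed part of $\CH_{\beta_1}^!\cdots\CH_{\beta_{n-m}}^![\CZ(\Theta')]$. Both the Gysin maps and the open and closed conditions come from level $\hh$, where the pushforward of $[\CZ(\Theta')]$ is zero by the first paragraph. This proves \eqref{eq:claim}.

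Let $\Pi$ be the weighted average of the operators $\bn(b)$, with $b$ of size $m$, which projects to the characters indexed by $\mathcal T$. By \eqref{eq:equiv} and \eqref{eq:claim}, all nonsingular Whittaker integrals of $\Pi\Psi$ vanish. By \cite{KS}, every section on $G_n$ at $X=1$ is a sum of Siegel--Weil sections of $V$ and $\BV$. On the big cell, such a sum is the Fourier transform of the integrable function given by its nonsingular Whittaker integrals. So it vanishes if they do. Apply this to $\Pi\Psi$ modulo $\epsilon$, and then to its coefficient of $\epsilon$. We get $\Pi\Psi=0$. Hence $\Wh_{(\xx,0)}(\Psi)=\Wh_{(\xx,0)}(\Pi\Psi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the function on $\Emb(\bW_v,V)$ whose value on $O_L$ is $D(L^\circ)/\vol O_L$. By Proposition \ref{prop:trace}, it is invariant under every $K^{[\hh]}$. These parahoric subgroups generate $\U(V)$, which acts transitively. So the function is a constant $c$, and $D-c\,\Den$ vanishes on $L^\circ$ for every regular $L$. Since $L^\circ-L$ is a combination of larger chains, Lemma \ref{lem:induct} and descending induction give $D=c\,\Den$.
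\end{proof}

\section{Proof of the Iwahori-level conjecture}\label{sec:conj}

In this section $n=2N$, the set $\TT$ consists of the odd integers, and $\alpha$ and $\beta$ are as in Theorem \ref{thm:conj}. Thus $e=2$ and $j_0=n$.

Let $\Phi_\beta^{\mathrm{std}}$ be the section which agrees with $\Phi_{1_\beta}$ on the hyperspecial subgroup $\Gamma_0$. The density of \cite[Definition 2.1]{CHLZ} is
\[
W_\beta(B,r)=q^{-n(n-b_1)}\int\Phi_\beta^{\mathrm{std}}(w_1\cdots w_n\bn(b))\,\psi(-\tr Bb)\,db,\qquad X=q^{-2r},
\]
and $W'_\beta(B)$ is obtained by applying $-d/dX$ at $X=1$. The power of $q$ appears because the measure used there gives volume $1$ to $\Lambda_{n-b_1}$.

For $1\le a\le N$, put $y_a=\ell_{2a-1}/\ell_{1-2a}$ and $c_a=2a-1-b_a$. The conditions on $\beta$ become $c_1\in\{0,1\}$ and $c_{a+1}-c_a\in\{0,2\}$.

\begin{proposition}\label{prop:residue}
For $\sigma\in\{-1,0,1\}^N$, we have
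\[
\Big\langle\ell_\alpha\prod_ay_a^{\sigma_a}\Big\rangle=\sum_\beta C_{c_N}\prod_a(-q)^{c_a\sigma_a}.
\]
\end{proposition}
\begin{proof}
We list the points of $Y$, one pair $(\ell_{2a-1},\ell_{1-2a})$ at a time. We have $\rho_0=(1-q)(\ell_1-\ell_{-1})(\ell_1+q\ell_{-1})$. So the first pair is zero or has $y_1\in\{1,-q\}$. Let $j=2a$ with $1\le a<N$, and let $(u,w)$ and $(u',w')$ be the pairs numbered $a$ and $a+1$. Then
\begin{gather*}
d_j=u'-u,\qquad d_{-j}=w-w',\\
r_j=(u'+qw')-q(w+qu),\qquad r_{-j}=(w+qu)-q(u'+qw').
\end{gather*}
If $(u,w)=0$, the equations $\rho_{\pm j}=0$ force $u'+qw'=0$. If $uw(w+qu)\ne0$, they have three solutions:
\[
\begin{array}{c|ccc}
(u',w')&(u,w)&(q^2u,w)&(u,q^{-2}w)\\ \hline
J_a&uw&-u(w+qu)&-w(w+qu)/q
\end{array}
\]
Here $J_a$ is the Jacobian $\partial(\rho_j,\rho_{-j})/\partial(u',w')$, divided by its value $-(1-q^2)^2$ at $\one$. By induction, the zero pairs form an initial segment, and every nonzero pair has $y_a=(-q)^i$ with $i\ge0$. In particular $w+qu\ne0$ for every nonzero pair.

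Suppose that exactly the first $a\ge1$ pairs vanish at $z\in Y$. Then $d_{\pm2a}(z)\ne0$. So the local ideal of $Y$ at $z$ contains $r_{\pm2a}$, and hence the linear form $w+qu$ of the $a$-th pair. This form and the $2a-1$ quadrics $\rho_i$ with $|i|<2a$ have no nontrivial common zero in the first $2a$ variables. They therefore form a regular sequence, whose ideal contains all forms of degree $2a$ in these variables. Our monomial lies in this ideal, so its residue at $z$ is zero.

At the other points we normalize $\ell_{-1}=1$. The Jacobian matrix of the equations of $Y$ is block triangular. Its first entry, divided by the value at $\one$, is $J_0=1$ for $y_1=1$ and $J_0=-1$ for $y_1=-q$. The contribution of such a point $z\ne\one$ in Definition \ref{def:vol} is
\[
\prod_ay_a^{\sigma_a}\cdot\frac1{J_0}\cdot\prod_{a=1}^{N-1}\frac{\ell_{2a-1}\ell_{1-2a}}{J_a}\cdot\frac{(1-q^2)\ell_{n-1}\ell_{1-n}}{\rho_n}.
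\]
By the table, the factor of index $a$ is $1$ when $y_{a+1}=y_a$. The two solutions with $y_{a+1}=q^2y_a$ give $-1/(1+qy_a)$ and $-qy_a/(1+qy_a)$, whose sum is $-1$. Modulo $\xi$ we have $\rho_n=(1-q)(\ell_{1-n}-\ell_{n-1})(\ell_{1-n}+q\ell_{n-1})$, so the last factor is
\[
\frac1{1-y_N}-\frac1{1+qy_N}.
\]
Collect the points with $y_a=(-q)^{c_a}$ for all $a$. There are $\lceil c_N/2\rceil$ signs, so their total weight is $C_{c_N}$. The excluded point $\one$ is the one with $c_N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
The origin and all the $\beta$ lie in the closure of the facet of $\alpha$. So $\Phi_\alpha^{\mathrm{std}}$ and the $\Phi_{1_\beta}$ are $\Gamma_\alpha$-fixed. For a sign change $w$, write $\ell_{w\alpha}=\ell_\alpha\prod_ay_a^{\sigma_a}$. Then $\chi_\beta(w)=\chi_\alpha(w)\prod_a(-q)^{c_a\sigma_a}$. Proposition \ref{prop:residue} therefore gives
\[
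\Phi_{\alpha,1}=\Phi_\alpha^{\mathrm{std}}+\epsilon\sum_\beta C_{c_N}\Phi_{1_\beta}.
\]
We apply $\Wh_\xx$. Since $W_\alpha(B,0)=0$, the normalizing power of $X$ has no effect, and
\[
\pDen_{\alpha,1}(\xx)=q^{n(n-1)}\Big\{W'_\alpha(B)-\sum_\beta q^{n(1-b_1)}C_{n-1-b_N}W_\beta(B,0)\Big\}.
\]
By \eqref{eq:volK}, $q^{n(n-1)}/\vol K=q^{6N^2-N}(q+1)^{-2}(q^2-1)^{1-N}$. The result now follows from Theorem \ref{thm:local}.
\end{proof}

\begin{thebibliography}{CHLZ}

\bibitem[BH]{BH} J.~H. Bruinier and B. Howard, \emph{Arithmetic volumes of unitary Shimura varieties}, arXiv:2105.11274.

\bibitem[Che]{Chen} R.~C. Chen, \emph{Co-rank $1$ arithmetic Siegel--Weil I: local non-Archimedean}, arXiv:2405.01426.

\bibitem[Cho1]{Cho1} S. Cho, \emph{The basic locus of the unitary Shimura variety with parahoric level structure, and special cycles}, preprint, 2018.

\bibitem[Cho2]{Cho2} S. Cho, \emph{Special cycles on unitary Shimura varieties with minuscule parahoric level structure}, arXiv:2002.00172.

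\bibitem[CHLZ]{CHLZ} S. Cho, Q. He, C.-h. Lee and Z. Zhang, \emph{Arithmetic Siegel--Weil formulas for unitary Shimura varieties with Iwahori levels}, arXiv:2611.32570.

\bibitem[CHZ]{CHZ} S. Cho, Q. He and Z. Zhang, \emph{On the Kudla--Rapoport conjecture for unitary Shimura varieties with maximal parahoric level structure at unramified primes}, arXiv:2312.16906.

\bibitem[Din]{Ding} Z. Ding, \emph{A toy model of shtukas}, arXiv:1802.04482.

\bibitem[FYZ]{FYZ} T. Feng, Z. Yun and W. Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, arXiv:2601.18557.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[G\"or]{Gor} U. G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. \textbf{321} (2001).

\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{Principles of algebraic geometry}, Wiley, 1978.

\bibitem[Guo]{Guo} Z. Guo, \emph{Modular heights of unitary Shimura varieties III: proof of the main theorem}, arXiv:2606.19158.

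\bibitem[KR1]{KR1} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. \textbf{184} (2011).

\bibitem[KR2]{KR2} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties II: global theory}, J. Reine Angew. Math. \textbf{697} (2014).

\bibitem[KS]{KS} S. Kudla and W.~J. Sweet, \emph{Degenerate principal series representations for $\mathrm U(n,n)$}, Israel J. Math. \textbf{98} (1997).

\bibitem[LZ]{LZ} C. Li and W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Luo]{Luo} Y. Luo, \emph{Kudla--Rapoport conjecture for unramified maximal parahoric level}, arXiv:2504.18528.

\bibitem[LMZ]{LMZ} Y. Luo, A. Mihatsch and Z. Zhang, \emph{Unitary Shimura varieties at ramified primes and arithmetic transfer}, arXiv:2504.17484.

\bibitem[Mul]{Mul} J. Muller, \emph{The Bruhat--Tits stratification for basic unramified $GU(1,n-1)$ Rapoport--Zink spaces at arbitrary parahoric level}, arXiv:2510.00580.

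\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling and W. Zhang, \emph{On Shimura varieties for unitary groups}, arXiv:1906.12346.

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141}, Princeton, 1996.

\bibitem[Ray]{Ray} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974).

\bibitem[Ter]{Ter} U. Terstiege, \emph{Intersections of special cycles on the Shimura variety for $GU(1,2)$}, J. Reine Angew. Math. \textbf{684} (2013).

\bibitem[Vis]{Vis} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. \textbf{97} (1989).

\bibitem[Zha]{Zha} Z. Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, arXiv:2112.11994.

\bibitem[Zhu]{Zhu} B. Zhu, \emph{Arithmetic Siegel--Weil formula on $\mathcal X_0(N)$: singular terms}, arXiv:2401.06368.

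\end{thebibliography}
\end{document}
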